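\documentclass[11pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\at}{\mathtt{AT}}
\newcommand{\hf}{\mathtt{HF}}
\newcommand{\fr}{\mathrm{f}}
\newcommand{\bc}{\beta_{\mathrm{c}}}
\newcommand{\st}{\leq_{\mathrm{st}}}
\newcommand{\wa}{\mathbf{a}}
\newcommand{\wb}{\mathbf{b}}
\newcommand{\wc}{\mathbf{c}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{On the antiferromagnetic Ashkin--Teller model\\ beyond the perturbative regime}
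\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the isotropic Ashkin--Teller model on $\Z^d$, a pair $(\tau,\tau')$ of Ising configurations with two-spin coupling $J>0$ and four-spin coupling $U<0$. Dober showed that $\tau$ is disordered and $\tau\tau'$ is antiferromagnetically ordered if $J$ is small and $-U$ is large. We remove the restriction on $J$. On $\Z^2$, correlations of $\tau$ decay exponentially whenever $U\leq -J$, a region that contains the whole of this antiferromagnetic phase, and $\tau\tau'$ is ordered once $-U>J+\frac12\log(1+\sqrt2)$. On $\Z^d$, both properties hold for $-U\geq J+K\frac{\log d}{d}$, with $K$ an absolute constant.

The main tool is a correlation inequality which bounds the model by the ferromagnet obtained by removing the signs from its high-temperature expansion. In the plane, it also yields a fully disordered phase for every $J>0$, localisation of the associated staggered six-vertex height function, and exponential decay of the two-point function of the four-state Potts antiferromagnet at all temperatures, including uniform proper four-colourings.
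\end{abstract}

\section{Introduction}

\subsection{The Ashkin--Teller model with negative four-spin coupling}
In Fan's formulation~\cite{Fan72}, the isotropic \emph{Ashkin--Teller} (AT) model~\cite{AT43} places two spins $\tau_x,\tau'_x\in\{-1,1\}$ at each vertex of a graph, with energy
\[
-\sum_{xy}\big(J\tau_x\tau_y+J\tau'_x\tau'_y+U\tau_x\tau_y\tau'_x\tau'_y\big).
\]
We always take $J>0$. For $U\geq0$, the phase diagram on $\Z^2$ was established by Aoun, Dober and Glazman~\cite{ADG24}, following~\cite{Pfi82,GP23}. For $U<0$ the interactions compete, and three phases are predicted on $\Z^2$~\cite{DBGK80}: a ferromagnetic one, a disordered one, and a \emph{partial antiferromagnetic} one, where $\tau$ is disordered but $\tau\tau'$ follows a chessboard pattern.

Several correlation inequalities survive as long as $\cosh 2J\geq e^{-2U}$~\cite{PV97,CS00,Lis20}. This region contains the self-dual curve $\sinh 2J=e^{-2U}$, which is the setting of the recent results on delocalisation and scaling limits~\cite{GL23,DKLM26,OAI26}. The partial antiferromagnetic phase lies outside it. The existence of that phase was proved by Dober~\cite[Theorem~1]{Dob24} for $J<\varepsilon$ and $U<-1/\varepsilon$, with $\varepsilon=\varepsilon(d)$ small, and we know of no later improvement. His proof counts paths and contours, and it uses the smallness of $J$ to show that $\tau$ is disordered. In the current article we treat all $J>0$, and in the plane we prove the disorder of $\tau$ throughout the phase.

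\paragraph{Relation to the Potts antiferromagnet.}
On the line $U=-J$, flipping both spins on one sublattice turns the AT model into the four-state Potts antiferromagnet at inverse temperature $4J$. On $\Z^2$, this model is expected to be disordered even at zero temperature~\cite{FS99}, where it is the uniform proper four-colouring. Exponential decay for this measure is part of~\cite[Problem~3.2]{Sok01}. Coupling methods give strong spatial mixing at all temperatures for six or more colours~\cite{AMMV05,GJMP06}, and above a positive temperature for four colours~\cite{GJMP06}. The related problem of sampling four- and five-colourings is treated in~\cite{PR26}.

\subsection{Definition of the models}
\paragraph{The Ashkin--Teller model.}
Let $d\geq2$ and $\B_n:=\{-n,\dots,n\}^d$. Let $E_n$ be the set of edges of $\Z^d$ that meet $\B_n$, let $V_n$ be the set of their endpoints, and put $\partial_n:=V_n\setminus\B_n$. For a spin configuration $\sigma$, an edge $e=xy$ and a finite set $A$ of vertices, write $\sigma_e:=\sigma_x\sigma_y$ and $\sigma^A:=\prod_{x\in A}\sigma_x$. The \emph{free} AT measure on pairs $\tau,\tau'\in\{-1,1\}^{V_n}$ is
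\[
\at^{\fr}_{n,J,U}[\tau,\tau']\propto\prod_{e\in E_n}\exp\big(J\tau_e+J\tau'_e+U\tau_e\tau'_e\big).
\]
Let $\eta^\pm_x:=(-1)^{x_1+\dots+x_d}$. Three further measures $\at^{\xi}_{n,J,U}$ are obtained by conditioning on the following identities on $\partial_n$:
\[
\xi=(+,+):\ \tau=\tau'=1;\qquad \xi=(+,\pm):\ \tau=1,\ \tau'=\eta^\pm;\qquad \xi=\pm:\ \tau\tau'=\eta^\pm.
\]
Expectations are denoted by $\langle\cdot\rangle^\xi_{n,J,U}$. We write $\bc(d)$ for the critical point of the Ising model with weight $\prod_e e^{\beta\sigma_e}$ and $m^*(\beta)$ for its spontaneous magnetisation. Recall that $\bc(2)=\frac12\log(1+\sqrt2)$.

\paragraph{The staggered six-vertex height function.}
Let $d=2$, and let $(\Z^2)^*$ be the dual lattice. A \emph{height function} is a map $h:\Z^2\cup(\Z^2)^*\to\Z$ that is even on $\Z^2$ and changes by $\pm1$ from a vertex of $\Z^2$ to each of the four nearest dual vertices. We impose $h=1-\eta^\pm$ on $\Z^2\setminus\B_n$ and $h=1$ on $(\Z^2)^*\setminus[-n,n]^2$. An edge $e\in E_n$ has weight $\wa$ if $h$ differs at the endpoints of its dual $e^*$, weight $\wb$ if $h$ differs at the endpoints of $e$, and weight $\wc$ otherwise. The measure $\hf^{0/2,1}_{n,\wa,\wb,\wc}$ is proportional to the product of these weights.

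\paragraph{The Potts antiferromagnet.}
Let $d=2$ and $\beta\in(0,\infty]$. The measure $\mathtt{Potts}_{n,\beta}$ on colourings $\chi:\B_n\to\{1,2,3,4\}$ is proportional to $e^{-\beta N(\chi)}$, where $N(\chi)$ counts the monochromatic edges inside $\B_n$. For $\beta=\infty$, it is uniform on proper colourings.

\subsection{Statement of main results}
Distances and diameters refer to the maximum norm $\norm{\cdot}$.

\paragraph{Partial antiferromagnetic phase for all $J$.}
Under the boundary condition $(+,\pm)$, extend $\tau\tau'$ by $\eta^\pm$ outside $V_n$, and let $\cC$ be the infinite connected component of $\{x:\tau_x\tau'_x=\eta^\pm_x\}$.

\begin{theorem}\label{thm:af}
There is an absolute constant $K$ with the following property. Let $d\geq2$, $J>0$ and $U\leq-J$, and consider the conditions
\[
\textup{(a)}\ \ d=2,\qquad\quad \textup{(b)}\ \ e^{2U}\sinh 2J<\tanh\bc(d),\qquad\quad \textup{(c)}\ \ -U\geq J+K\tfrac{\log d}{d}.
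\]
\begin{enumerate}[label=(\roman*)]
\item If any one of \textup{(a)}, \textup{(b)}, \textup{(c)} holds, there is $c>0$ such that, for all $n\geq1$ and $x\in\B_n$,
\[
0\leq\langle\tau_x\rangle^{+,\pm}_{n,J,U}\leq e^{-c(n-\norm{x})}.
\]
\item If $-U>J+\bc(d)$, which is the case under \textup{(c)}, then, for all $n\geq1$ and $x\in\B_n$,
\[
\eta^\pm_x\,\langle\tau_x\tau'_x\rangle^{+,\pm}_{n,J,U}\geq m^*(-U-J)>0.
\]
\item If \textup{(c)} holds, or if $d=2$ and $-U>J+\bc(2)$, there are $c,C>0$ such that, for all $n,\ell\geq1$,
\[
\at^{+,\pm}_{n,J,U}\big[\Z^d\setminus\cC\text{ has a connected component of diameter at least }\ell\big]\leq Cn^de^{-c\ell}.
\]
\end{enumerate}
Under \textup{(c)}, one may take $c=-U-J$ and $C=3^d$.
\end{theorem}

Taking $J$ small, $-U$ large and $\ell$ of size $\log n$ recovers~\cite[Theorem~1]{Dob24}. The principal new case is (a), which holds up to and including the Potts line. No such statement should be expected for large $d$, where the Potts antiferromagnet orders at low temperature~\cite{PS20}.

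\paragraph{The disordered phase in the plane.}
On $\Z^2$, the method reaches past the Potts line, to
\begin{equation}\label{eq:D}\tag{D}
J>0\geq U\qquad\text{and}\qquad \sinh 2J<(\sqrt2-1)\big(\cosh 2J+e^{-2U}\big).
\end{equation}
This region contains all $J>0$ and $U\leq\min\{0,-J+\frac14\log2\}$. Its boundary passes through the Ising critical point $(\bc(2),0)$.

\begin{theorem}\label{thm:dis}
Let $d=2$ and assume~\eqref{eq:D}. There are $c,C>0$ such that the following holds for all $n\geq1$ and $x,y\in\B_n$.
\begin{enumerate}[label=(\roman*)]
\item $|\langle\tau_x\tau_y\rangle^{\fr}_{n,J,U}|\leq Ce^{-c\norm{x-y}}$.
\item If $U\geq-J$, then also
\[
|\langle\tau_x\tau'_x\tau_y\tau'_y\rangle^{\fr}_{n,J,U}|\leq Ce^{-c\norm{x-y}}\quad\text{and}\quad
|\langle\tau_x\rangle^{+,+}_{n,J,U}|,\ |\langle\tau_x\tau'_x\rangle^{+,+}_{n,J,U}|\leq e^{-c(n-\norm{x})}.
\]
\item If $U=-J$, then $|\langle\tau_x\tau'_x\rangle^{+,\pm}_{n,J,U}|\leq e^{-c(n-\norm{x})}$.
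\end{enumerate}
\end{theorem}

Thus an interval of fully disordered values of $U$ exists for every $J>0$. Moreover, by (iii), the set of $(J,U)\in(0,\infty)\times\R$ with $\liminf_n\langle\tau_0\tau'_0\rangle^{+,\pm}_{n,J,U}>0$ avoids the line $U=-J$. Its connected component containing the region of~\cite{Dob24} therefore lies in $\{U<-J\}$. In this sense, Theorem~\ref{thm:af}(i) covers the entire planar antiferromagnetic phase, wherever its boundary is.

We do not locate that boundary. We also leave open the strip between~\eqref{eq:D} and the self-dual curve, which exists for $J>\bc(2)$ and has width less than $\frac14\log2$ in the variable $U$.

\paragraph{Localisation in the staggered six-vertex model.}
Bounded variance of $h_0$ was proved in~\cite[Theorem~2]{Dob24} for $\wa/\wc$ small and $\wb/\wc$ large. We obtain it in an explicit range.

\begin{theorem}\label{thm:hf}
Let $0<\wa<\wc$ and $\wb\geq\wa+\wc$. There are $c,C>0$ such that, for all $n,k\geq1$,
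\[
\hf^{0/2,1}_{n,\wa,\wb,\wc}\big[|h_0|\geq k\big]\leq Ce^{-ck}.
\]
If $\wb>(1+\sqrt2)(\wa+\wc)$, then the expectation of $\eta^\pm_x(-1)^{h_x/2}$ is bounded below by a positive constant, uniformly in $n$ and $x\in\B_n$.
\end{theorem}

\paragraph{Four-colourings of the square lattice.}
On the Potts line, the rate of decay stays positive down to zero temperature.

\begin{theorem}\label{thm:potts}
There is $c>0$ such that, for all $\beta\in(0,\infty]$, $n\geq1$ and $x,y\in\B_n\subset\Z^2$,
\[
\big|\mathtt{Potts}_{n,\beta}[\chi_x=\chi_y]-\tfrac14\big|\leq e^{-c\norm{x-y}}.
\]
\end{theorem}

This concerns the two-point function under free boundary conditions. Uniqueness of the Gibbs measure, which is also asked for in~\cite{Sok01}, is not proved here.

\paragraph{A comparison inequality.}
Let $G=(V,E)$ be a finite graph, let $P,P'\subseteq V$, and let $\Sigma$ be the set of pairs $\sigma,\sigma'\in\{-1,1\}^V$ with $\sigma=1$ on $P$ and $\sigma'=1$ on $P'$. Fix $t,t'\in(0,1)$. For $r\in\R$ and $A,A'\subseteq V$, set
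\begin{equation}\label{eq:Z}
Z_r(A,A'):=\frac1{|\Sigma|}\sum_{(\sigma,\sigma')\in\Sigma}\sigma^A(\sigma')^{A'}\prod_{e\in E}\big(1+t\sigma_e+t'\sigma'_e+r\sigma_e\sigma'_e\big),
\end{equation}
and write $Z_r:=Z_r(\varnothing,\varnothing)$ and $\langle\sigma^A(\sigma')^{A'}\rangle_r:=Z_r(A,A')/Z_r$.

\begin{theorem}\label{thm:comp}
Suppose that
\begin{equation}\label{eq:H}
\max\{|r|,tt'\}\leq\rho\leq\min\{t,t'\}.
\end{equation}
Then $Z_r,Z_\rho>0$ and, for all $A,A'\subseteq V$,
\[
\big|\langle\sigma^A(\sigma')^{A'}\rangle_r\big|\leq\langle\sigma^A(\sigma')^{A'}\rangle_\rho\leq\langle\sigma^A\rangle_\rho.
\]
\end{theorem}

Griffiths' classical comparison removes the sign of a coupling constant. It replaces $U$ by $|U|$, which gives an ordered model when $J$ is large. Theorem~\ref{thm:comp} removes the sign of a Fourier coefficient of the edge weight instead. For $U\leq-J$, this exchanges the quantities $\tanh2J$ and $e^{2U}\sinh2J$. As $\tanh 2J<1$, the resulting ferromagnet is always on the high-temperature side of the self-dual curve.

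\subsection{Overview and organisation of the article}
\begin{itemize}
\setlength\itemsep{0.1em}
\item Section~\ref{sec:notation} fixes notation and lists the known results that we use.
\item In Section~\ref{sec:rep}, we prove Theorem~\ref{thm:comp}. We start from the random-cluster representation of~\cite{CM97,PV97} and, as in~\cite{GJ09}, view high-temperature graphs as uniform even subgraphs of it. The new observation is that their signs then average to a positive and \emph{decreasing} function, to which the FKG inequality applies.
\item In Section~\ref{sec:proofs}, we deduce Theorems~\ref{thm:af} and~\ref{thm:dis}. The order of $\tau\tau'$ comes from a comparison with the Ising model in the spirit of~\cite{Pfi82}, and case (c) from the contour count of~\cite{LM98}.
\item Sections~\ref{sec:hf} and~\ref{sec:potts} contain the proofs of Theorems~\ref{thm:hf} and~\ref{thm:potts}. The latter needs a strict version of the comparison, which is proved in Appendix~\ref{sec:strict}.
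\end{itemize}

\section{Notation and known results}\label{sec:notation}

\paragraph{Percolation configurations.}
Configurations are subsets of an edge set, ordered by inclusion, and pairs of configurations are ordered componentwise. Under symmetric difference $\triangle$, they form a vector space over $\mathbb F_2$. For a set of edges $\gamma$, let $\partial\gamma$ be the set of vertices of odd degree in $\gamma$. We write $\mu[g]$ for the expectation of $g$, and $\mu\st\nu$ if $\mu[g]\leq\nu[g]$ for all increasing $g$. A measure satisfies the \emph{lattice condition} if $\mu[\omega\vee\tilde\omega]\mu[\omega\wedge\tilde\omega]\geq\mu[\omega]\mu[\tilde\omega]$ for all $\omega,\tilde\omega$. In that case increasing functions have non-negative covariance~\cite{FKG71}, also after conditioning on the states of some edges. Strict positivity of $\mu$ is not needed for this. For the Edwards--Sokal coupling, duality and the comparison inequalities of FK-percolation, see~\cite{Gri06}.

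\paragraph{Griffiths' inequalities.}
In the Ising model with non-negative couplings, and in the AT model with $J,U\geq0$, expectations of products of spins under free or plus boundary conditions are non-negative. They do not decrease if couplings are increased, edges are added, or spins are conditioned to be $1$~\cite{KS68}. In particular, if $U\geq0$, $x,y\in\B_n$, $0\leq k\leq n-\norm{x}$ and $\norm{x-y}>k$, then
\begin{equation}\label{eq:gks}
\langle\tau_x\rangle^{+,+}_{n,J,U}\leq\langle\tau_0\rangle^{+,+}_{n-\norm{x},J,U}\qquad\text{and}\qquad
\langle\tau_x\tau_y\rangle^{+,+}_{n,J,U}\leq\langle\tau_0\rangle^{+,+}_{k,J,U}.
\end{equation}

\paragraph{Further input.}
We rely on the following four results, in which $c>0$ depends on the parameters only.
\begin{enumerate}[label=(F\arabic*)]
\setlength\itemsep{0.1em}
\item\label{F:ising} For $\beta<\bc(d)$, the Ising model in $\B_n$ with plus boundary condition has magnetisation at most $e^{-cn}$ at the origin~\cite{ABF87,DRT19}.
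\item\label{F:fk} Let $q\geq1$ and $p/(1-p)<\sqrt q$. Under the free FK measure on any finite subgraph of $\Z^2$, two vertices $x,y$ are connected with probability at most $e^{-c\norm{x-y}}$~\cite{BD12}.
\item\label{F:at} Let $d=2$, $J>0$, $U\geq0$ and $e^{2U}\sinh2J<1$. Then $\langle\tau_0\rangle^{+,+}_{n,J,U}\leq e^{-cn}$. For $U>J$, this is~\cite[Proposition~1.1]{ADG24} combined with Griffiths' inequalities. For $0<U\leq J$, it is~\cite[Theorem~3 and Appendix~A]{ADG24}, and for $U=0$ it is~\ref{F:ising}.
\item\label{F:lm} Call a finite non-empty set $S\subset\Z^d$ a \emph{droplet} if $S$ and $\Z^d\setminus S$ are connected, and call the set of edges leaving it a \emph{contour}. There is an absolute constant $K_0$ such that, for all $d\geq2$ and $m\geq1$, at most $d^{K_0m/d}$ droplets contain the origin and have a contour of size $m$~\cite{LM98}; see also~\cite{BB07}.
\end{enumerate}

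\section{A signed graphical representation}\label{sec:rep}

\subsection{The representation}\label{sec:repdef}
Consider the setting of Theorem~\ref{thm:comp}. Under $\mathbf P$, let $\omega,\omega'\subseteq E$ be random, independently over the edges, such that an edge belongs to both, only to $\omega$, only to $\omega'$, or to neither with respective probabilities
\[
u_{11}=\rho,\qquad u_{10}=t-\rho,\qquad u_{01}=t'-\rho,\qquad u_{00}=1-t-t'+\rho.
\]
These are non-negative by~\eqref{eq:H}, which gives $u_{00}\geq(1-t)(1-t')$. For $\gamma,\gamma'\subseteq E$,
\begin{equation}\label{eq:incl}
\mathbf P[\gamma\subseteq\omega,\ \gamma'\subseteq\omega']=t^{|\gamma\setminus\gamma'|}\,(t')^{|\gamma'\setminus\gamma|}\,\rho^{|\gamma\cap\gamma'|}.
\end{equation}
Define
\[
\cZ_A(\omega):=\{\gamma\subseteq\omega:\partial\gamma\,\triangle\,A\subseteq P\},\qquad
\cZ'_{A'}(\omega'):=\{\gamma'\subseteq\omega':\partial\gamma'\,\triangle\,A'\subseteq P'\},
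\]
and omit the subscript when it is empty. Then $\cZ(\omega)$ is a vector space, and $\cZ_A(\omega)$ is either empty or one of its cosets. The same holds for $\cZ'$. Let $\cF_{A,A'}$ be the increasing event that $\cZ_A(\omega)$ and $\cZ'_{A'}(\omega')$ are both non-empty. Set $\lambda:=r/\rho\in[-1,1]$ and
\[
f_{A,A'}(\omega,\omega'):=\frac{1}{|\cZ(\omega)|\,|\cZ'(\omega')|}\sum_{\gamma\in\cZ_A(\omega)}\ \sum_{\gamma'\in\cZ'_{A'}(\omega')}\lambda^{|\gamma\cap\gamma'|},\qquad f:=f_{\varnothing,\varnothing}.
\]

\begin{lemma}\label{lem:sign}
The function $f$ is strictly positive and decreasing, and $|f_{A,A'}|\leq f\,\mathbf 1_{\cF_{A,A'}}$.
\end{lemma}

\begin{proof}
Let $T\subseteq E$ contain each edge independently with probability $(1-\lambda)/2$, and consider the $\mathbb F_2$-bilinear form $Q_T(\gamma,\gamma'):=|T\cap\gamma\cap\gamma'|\bmod2$. Then
\begin{equation}\label{eq:T}
\lambda^{|\gamma\cap\gamma'|}=\mathbf E_T\big[(-1)^{Q_T(\gamma,\gamma')}\big].
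\end{equation}
Fix $T$ and $(\omega,\omega')\in\cF_{A,A'}$, and let $R_T=R_T(\omega,\omega')$ be the rank of $Q_T$ on $\cZ(\omega)\times\cZ'(\omega')$. For $\gamma\subseteq E$, let $L(\gamma)$ be the linear form $Q_T(\gamma,\cdot)$ on $\cZ'(\omega')$. The map $L$ is linear, and its restriction to $\cZ(\omega)$ has rank $R_T$.

For fixed $\gamma$, the average of $(-1)^{Q_T(\gamma,\gamma')}$ over $\gamma'\in\cZ'_{A'}(\omega')$ vanishes unless $L(\gamma)=0$. If $L(\gamma)=0$, it equals $\pm1$, and it equals $1$ when $A'=\varnothing$. The proportion of $\gamma\in\cZ_A(\omega)$ with $L(\gamma)=0$ is either $0$ or $2^{-R_T}$, and it is $2^{-R_T}$ when $A=\varnothing$. Hence the average over both $\gamma$ and $\gamma'$ has modulus at most $2^{-R_T}$, and it equals $2^{-R_T}$ when $A=A'=\varnothing$. By~\eqref{eq:T},
\begin{equation}\label{eq:rank}
|f_{A,A'}(\omega,\omega')|\leq\mathbf E_T\big[2^{-R_T(\omega,\omega')}\big]=f(\omega,\omega').
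\end{equation}
Outside $\cF_{A,A'}$, we have $f_{A,A'}=0$. Finally, $\cZ(\omega)$ and $\cZ'(\omega')$ grow with $(\omega,\omega')$, and the rank of a bilinear form is at least the rank of any restriction. So each $R_T$ is increasing, and $f$ is decreasing.
\end{proof}

We may therefore define two probability measures by
\begin{equation}\label{eq:phi}
\phi[\omega,\omega']\propto\mathbf P[\omega,\omega']\,|\cZ(\omega)|\,|\cZ'(\omega')|,\qquad
\pi[\omega,\omega']\propto\phi[\omega,\omega']\,f(\omega,\omega').
\end{equation}
Note that $|\cZ(\omega)|\propto2^{|\omega|+k(\omega)}$, where $k(\omega)$ counts clusters after the vertices of $P$ have been identified. Thus $\phi$ is the AT random-cluster measure of~\cite{CM97,PV97}.

\begin{proposition}\label{prop:rep}
We have $Z_r,Z_\rho>0$ and
\[
\langle\sigma^A(\sigma')^{A'}\rangle_\rho=\phi[\cF_{A,A'}],\qquad
\big|\langle\sigma^A(\sigma')^{A'}\rangle_r\big|\leq\pi[\cF_{A,A'}].
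\]
\end{proposition}

\begin{proof}
Expand the product in~\eqref{eq:Z}, sum over the spins, and use~\eqref{eq:incl}:
\begin{align*}
Z_r(A,A')&=\sum_{\gamma\in\cZ_A(E)}\ \sum_{\gamma'\in\cZ'_{A'}(E)}t^{|\gamma\setminus\gamma'|}(t')^{|\gamma'\setminus\gamma|}\,r^{|\gamma\cap\gamma'|}\\
&=\sum_{\omega,\omega'}\mathbf P[\omega,\omega']\sum_{\gamma\in\cZ_A(\omega)}\ \sum_{\gamma'\in\cZ'_{A'}(\omega')}\lambda^{|\gamma\cap\gamma'|}.
\end{align*}
The same computation applies with $(r,\lambda)$ replaced by $(\rho,1)$. It shows that $Z_\rho$ is the normalising constant of $\phi$ and that $Z_\rho(A,A')=Z_\rho\,\phi[\cF_{A,A'}]$. Consequently $Z_r(A,A')=Z_\rho\,\phi[f_{A,A'}]$. By Lemma~\ref{lem:sign}, $Z_r=Z_\rho\,\phi[f]>0$ and $|Z_r(A,A')|\leq Z_\rho\,\phi[f\mathbf 1_{\cF_{A,A'}}]=Z_r\,\pi[\cF_{A,A'}]$.
\end{proof}

\subsection{Positive association: proof of Theorem~\ref{thm:comp}}
The next lemma is due to Pfister and Velenik~\cite{PV97}. We include the short proof.

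\begin{lemma}\label{lem:fkg}
The measure $\phi$ satisfies the lattice condition.
\end{lemma}

\begin{proof}
The product measure $\mathbf P$ satisfies it because $u_{00}u_{11}-u_{10}u_{01}=\rho-tt'\geq0$. Further, $\cZ(\omega\cap\tilde\omega)=\cZ(\omega)\cap\cZ(\tilde\omega)$ and $\cZ(\omega\cup\tilde\omega)\supseteq\cZ(\omega)+\cZ(\tilde\omega)$. The dimension formula gives
\[
|\cZ(\omega\cup\tilde\omega)|\,|\cZ(\omega\cap\tilde\omega)|\geq|\cZ(\omega)|\,|\cZ(\tilde\omega)|,
\]
and likewise for $\cZ'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comp}]
By Lemmata~\ref{lem:sign} and~\ref{lem:fkg}, $\phi[fg]\leq\phi[f]\phi[g]$ for every increasing $g$. In other words,
\begin{equation}\label{eq:dom}
\pi\st\phi.
\end{equation}
Hence $\pi[\cF_{A,A'}]\leq\phi[\cF_{A,A'}]\leq\phi[\cF_{A,\varnothing}]$, and Proposition~\ref{prop:rep} concludes the proof.
\end{proof}

\subsection{The isotropic case}
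The AT weight of an edge is proportional to $1+a\tau_e+a\tau'_e+b\tau_e\tau'_e$, where
\[
a=\frac{\sinh2J}{\cosh2J+e^{-2U}},\qquad b=\frac{\cosh2J-e^{-2U}}{\cosh2J+e^{-2U}}.
\]
The map $(J,U)\mapsto(a,b)$ is a bijection from $(0,\infty)\times\R$ onto the triangle $\{a>0,\ 2a-1<b<1\}$, with inverse determined by
\begin{equation}\label{eq:inv}
\tanh2J=\frac{2a}{1+b},\qquad e^{2U}\sinh2J=\frac{2a}{1-b}.
\end{equation}
The three values $1+2a+b$, $1-b$, $1-2a+b$ of the weight are proportional to $e^{2J+U}$, $e^{-U}$, $e^{-2J+U}$. Therefore
\begin{equation}\label{eq:dict}
U\geq0\iff b\geq a^2,\qquad\qquad U\leq-J\iff -b\geq a,
\end{equation}
and the cases of equality correspond. Given $J>0\geq U$, put
\[
b^\sharp:=\max\{-b,a^2\}.
\]
Since $2a-1<a^2\leq b^\sharp<1$, the point $(a,b^\sharp)$ corresponds to couplings $J^\sharp>0$ and $U^\sharp\geq0$. Write $\xi^\sharp:=\fr$ if $\xi=\fr$, and $\xi^\sharp:=(+,+)$ otherwise.

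\begin{corollary}\label{cor:iso}
Let $d\geq2$, $J>0\geq U$ and $A\subseteq\B_n$. The inequality
\begin{equation}\label{eq:iso}
\big|\langle\tau^A\rangle^{\xi}_{n,J,U}\big|\leq\langle\tau^A\rangle^{\xi^\sharp}_{n,J^\sharp,U^\sharp}
\end{equation}
holds in each of the following cases:
\begin{enumerate}[label=(\roman*)]
\setlength\itemsep{0.1em}
\item $U\geq-J$ and $\xi\in\{\fr,(+,+)\}$;
\item $U\leq-J$ and $\xi\in\{\fr,\pm,(+,\pm)\}$.
\end{enumerate}
In case (i), and also when $U=-J$ and $\xi=(+,\pm)$, the right side of~\eqref{eq:iso} bounds $|\langle(\tau\tau')^A\rangle^\xi_{n,J,U}|$ as well.
\end{corollary}

\begin{proof}
We apply Theorem~\ref{thm:comp} to the graph $(V_n,E_n)$.

(i) Take $(\sigma,\sigma')=(\tau,\tau')$ and $(t,t',r,\rho)=(a,a,b,b^\sharp)$, with $P=P'$ equal to $\varnothing$ or $\partial_n$. By~\eqref{eq:dict}, $-a\leq b\leq a^2$, which gives~\eqref{eq:H}. The two claims follow with $A'=\varnothing$ and $A'=A$.

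(ii) Take $(\sigma,\sigma')=(\tau,\eta^\pm\tau\tau')$. Since $\eta^\pm_e=-1$ on every edge, the edge weight becomes
\[
1+a\sigma_e-b\sigma'_e-a\sigma_e\sigma'_e.
\]
The three boundary conditions correspond to $(P,P')=(\varnothing,\varnothing)$, $(\varnothing,\partial_n)$ and $(\partial_n,\partial_n)$. By~\eqref{eq:dict}, $b^\sharp=-b\geq a$, so $(t,t',r,\rho)=(a,b^\sharp,-a,a)$ satisfies~\eqref{eq:H}. The comparison weight $1+a\sigma_e+b^\sharp\sigma'_e+a\sigma_e\sigma'_e$ is the AT weight of the pair $(\sigma,\sigma\sigma')$ with couplings $J^\sharp,U^\sharp$. This proves~\eqref{eq:iso}, where for $\xi=\pm$ we also enlarge $P$ to $\partial_n$ by Griffiths' inequalities. If $U=-J$ and $\xi=(+,\pm)$, then $t=t'$ and $P=P'$, whence $|\langle(\sigma')^A\rangle_r|\leq\langle(\sigma')^A\rangle_\rho=\langle\sigma^A\rangle_\rho$.
\end{proof}

\begin{lemma}\label{lem:sub}
If $U\leq-J<0$, then~\eqref{eq:D} holds. If $d=2$ and~\eqref{eq:D} holds, there is $c>0$ such that $\langle\tau_0\rangle^{+,+}_{k,J^\sharp,U^\sharp}\leq e^{-ck}$ for all $k\geq0$.
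\end{lemma}

\begin{proof}
For $J>0\geq U$, condition~\eqref{eq:D} says that $a<\sqrt2-1$, that is, $2a+a^2<1$. If $U\leq-J$, then $a\leq-b<1-2a$, so $a<\frac13<\sqrt2-1$. Since $2a-b<1$ always holds, \eqref{eq:D} implies $2a+b^\sharp<1$. By~\eqref{eq:inv}, this means $e^{2U^\sharp}\sinh2J^\sharp<1$, and~\ref{F:at} applies.
\end{proof}

\section{Proofs of Theorems~\ref{thm:af} and~\ref{thm:dis}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:dis}]
By Corollary~\ref{cor:iso}, each one-point function in the statement is at most $\langle\tau_x\rangle^{+,+}_{n,J^\sharp,U^\sharp}$ in modulus. This is at most $e^{-c(n-\norm{x})}$ by~\eqref{eq:gks} and Lemma~\ref{lem:sub}. Likewise, for $x\neq y$ and $N$ large, each two-point function is at most
\[
\langle\tau_x\tau_y\rangle^{\fr}_{n,J^\sharp,U^\sharp}\leq\langle\tau_x\tau_y\rangle^{+,+}_{N,J^\sharp,U^\sharp}\leq e^{-c(\norm{x-y}-1)}.\qedhere
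\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:af}]
Let $(\tau,\tau')$ have law $\at^{+,\pm}_{n,J,U}$, which we abbreviate to $\at$. Put $s:=\eta^\pm\tau\tau'$, so that $s=1$ outside $\B_n$, and $\beta:=-U-J\geq0$. The exponent of the edge weight is
\begin{equation}\label{eq:cond}
J(1-s_e)\tau_e-Us_e=J\tau_e+(-U-J\tau_e)s_e.
\end{equation}
Given $s$, the configuration $\tau$ is thus an Ising model with coupling $2J$ on $E_s:=\{e:s_e=-1\}$ and $0$ elsewhere. Given $\tau$, the configuration $s$ is an Ising model with all couplings at least $\beta$. Both have plus boundary conditions. The first fact yields
\begin{equation}\label{eq:path}
0\leq\langle\tau_x\rangle^{+,\pm}_{n,J,U}\leq\at[x\text{ is connected to }\partial_n\text{ in }E_s].
\end{equation}

\noindent\textbf{Step 1.} Part (i) under (a) or (b).

By Corollary~\ref{cor:iso}(ii) and~\eqref{eq:gks}, it is enough that $\langle\tau_0\rangle^{+,+}_{k,J^\sharp,U^\sharp}\leq e^{-ck}$. Under (a), this is Lemma~\ref{lem:sub}. In any dimension, letting $U^\sharp\to\infty$ and using Griffiths' inequalities bounds this quantity by the Ising magnetisation at coupling $2J^\sharp$. By~\eqref{eq:inv} and $b^\sharp=-b$, we have $\tanh2J^\sharp=e^{2U}\sinh2J$. So (b) means $2J^\sharp<\bc(d)$, and~\ref{F:ising} applies.

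\medskip\noindent\textbf{Step 2.} The bound in (ii), and part (iii) for $d=2$.

Conditioning on $\tau$ and using Griffiths' inequalities gives $\langle s_x\rangle^{+,\pm}_{n,J,U}\geq m^*(\beta)$, which is the bound in (ii).

Every component of $\Z^d\setminus\cC$ is a droplet contained in $\B_n$ whose contour lies in $E_s$. Let $d=2$ and $\beta>\bc(2)$. Given $\tau$, the FK representation of $s$ dominates the wired FK measure with $q=2$ and $p=1-e^{-2\beta}$, and all edges of $E_s$ are closed in it. The set of edges dual to $E_s$ is therefore dominated by a free subcritical FK measure. A component of diameter at least $\ell$ forces a dual connection between two points at distance at least $\ell$. Now~\ref{F:fk} and a union bound give (iii).

\medskip\noindent\textbf{Step 3.} The statements under (c).

Suppose that $\beta\geq(K_0+5)\frac{\log d}{d}$, and put $\theta:=d^{-5/d}$. Then $\theta\leq e^{-1/d}$, so $1-\theta\geq\frac1{2d}$, and
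\begin{equation}\label{eq:kappa}
\kappa:=\sum_{m\geq2d}2m(2d+1)\,d^{K_0m/d}e^{-\beta m}\leq5d\,\theta^{2d}\Big(\frac{2d}{1-\theta}+\frac1{(1-\theta)^2}\Big)\leq40\,d^{-7}<\frac12.
\end{equation}
We collect three facts about contours.

First, a contour $\Gamma$ has at least $2d$ edges. A droplet of diameter $\ell$ meets $\ell+1$ parallel hyperplanes, each of which contains at least two edges of its contour. So the droplet and the set of endpoints of $\Gamma$ both have diameter at most $|\Gamma|$. By~\ref{F:lm}, at most $(2d+1)d^{K_0m/d}$ contours of size $m$ have a given vertex as an endpoint.

Second, $E_s$ is a disjoint union of contours of droplets contained in $\B_n$. Indeed, for each component $M$ of $\{s=-1\}$ and each component $M'$ of $\Z^d\setminus M$, the edges between $M$ and $M'$ form such a contour.

Third, let $\Gamma_1,\dots,\Gamma_k$ be disjoint contours of droplets $S_1,\dots,S_k\subseteq\B_n$. Flipping $s$ on $S_1\triangle\cdots\triangle S_k$ changes $s_e$ exactly on $\bigcup_i\Gamma_i$. Conditioning on $\tau$, we obtain the Peierls bound
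\begin{equation}\label{eq:peierls}
\at[\Gamma_1\cup\dots\cup\Gamma_k\subseteq E_s]\leq e^{-2\beta\sum_i|\Gamma_i|}.
\end{equation}

On the event in~\eqref{eq:path}, the decomposition of $E_s$ contains a sequence $\Gamma_1,\dots,\Gamma_k$ such that $\Gamma_1$ touches $x$, consecutive contours share an endpoint, and $\Gamma_k$ touches $\partial_n$. In a shortest such sequence the contours are distinct, hence disjoint, and $\sum_i|\Gamma_i|\geq n-\norm{x}$. Use half of the exponent in~\eqref{eq:peierls} for this lower bound, and sum the other half over all sequences. A contour of size $m$ has at most $2m$ endpoints, so
\[
\langle\tau_x\rangle^{+,\pm}_{n,J,U}\leq e^{-\beta(n-\norm{x})}\sum_{k\geq1}\kappa^k\leq e^{-\beta(n-\norm{x})}.
\]
Similarly, the probability in (iii) is at most
\[
|\B_n|\sum_{m\geq\max\{\ell,2d\}}d^{K_0m/d}e^{-2\beta m}\leq(3n)^de^{-\beta\ell}.
\]
Finally, \eqref{eq:peierls} also holds for the Ising model at coupling $\beta$ with plus boundary condition. A minus spin lies in a droplet whose contour is present, which has probability at most $\kappa<\frac12$. Hence $\bc(d)\leq(K_0+5)\frac{\log d}{d}$, and the theorem holds with $K=K_0+6$.
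\end{proof}

\section{Localisation of the height function: proof of Theorem~\ref{thm:hf}}\label{sec:hf}
We use the following coupling from~\cite[Corollary~3.2, Proposition~5.1 and Lemma~5.2]{Dob24}.

\begin{lemma}\label{lem:coupling}
Let $\wa/\wc=\tanh2J$ and $\wb/\wc=e^{-2U}/\cosh2J$. One can couple $(\tau,\tau')\sim\at^{\pm}_{n,J,U}$, $h\sim\hf^{0/2,1}_{n,\wa,\wb,\wc}$ and a random set $\omega\subseteq E_n$ so that
\begin{enumerate}[label=(\roman*)]
\setlength\itemsep{0.1em}
\item $\tau_x\tau'_x=(-1)^{h_x/2}$ for all $x\in V_n$;
\item $e\in\omega$ whenever $h$ differs at the endpoints of $e^*$;
\item any $x,y\in\B_n$ are connected in $\omega$ with probability $\langle\tau_x\tau_y\rangle^{\pm}_{n,J,U}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:hf}]
Since $\wa<\wc$, we can choose $J,U$ as in Lemma~\ref{lem:coupling}. Then $e^{-2(U+J)}=\wb/(\wa+\wc)$, so $U\leq-J$.

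Suppose that $|h_0|\geq2k+2$, and let $o=(\frac12,\frac12)$. Then $|h_o-1|\geq2k$. Say $h_o\geq2k+1$, the other case being symmetric. For $1\leq i\leq k$, consider the component of $o$ among the dual vertices of height at least $2i+1$. Its outer boundary contains a circuit in $\B_n$ around $o$ whose edges separate the heights $2i+1$ and $2i-1$. These $k$ circuits are edge-disjoint and contained in $\omega$.

Each of them uses an edge $\{(j,0),(j,1)\}$ with $1\leq j\leq n$, and the $k$ values of $j$ are distinct. The function $m_j:=\min\{j,n+1-j\}$ takes each value at most twice, so one of these values satisfies $m_j\geq k/2$. The corresponding circuit surrounds $o$, and hence connects $x=(j,0)$ to some $y\in\B_n$ with $\norm{x-y}=m_j$. There are at most $8m_j$ such $y$. For each of them, Corollary~\ref{cor:iso}(ii), \eqref{eq:gks} and Lemma~\ref{lem:sub} give
\[
\langle\tau_x\tau_y\rangle^{\pm}_{n,J,U}\leq\langle\tau_x\tau_y\rangle^{+,+}_{n,J^\sharp,U^\sharp}\leq e^{-c(m_j-1)}.
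\]
The first claim follows, since
\[
\hf^{0/2,1}_{n,\wa,\wb,\wc}\big[|h_0|\geq2k+2\big]\leq\sum_{m\geq k/2}16m\,e^{-c(m-1)}.
\]

If $\wb>(1+\sqrt2)(\wa+\wc)$, then $-U-J>\bc(2)$. By~\eqref{eq:cond}, conditionally on $\tau$, the spins $s_x=\eta^\pm_x(-1)^{h_x/2}$ form an Ising model with plus boundary condition and couplings at least $-U-J$. Their expectations are thus at least $m^*(-U-J)>0$.
\end{proof}

\section{The Potts antiferromagnet: proof of Theorem~\ref{thm:potts}}\label{sec:potts}
Let $G=(V,E)$ be the subgraph of $\Z^2$ induced by $\B_n$, $n\geq1$. Identify the four colours with $\{-1,1\}^2$, and write $\chi_x=\eta^\pm_x\cdot(\sigma_x,\sigma'_x)$. An edge is monochromatic exactly when $\sigma_e=\sigma'_e=-1$. Its weight is therefore proportional to
\[
1+t\sigma_e+t\sigma'_e-t\sigma_e\sigma'_e,\qquad t=\frac{1-e^{-\beta}}{3+e^{-\beta}}\in\big(0,\tfrac13\big].
\]
Apply the construction of Section~\ref{sec:repdef} with $P=P'=\varnothing$, $t'=\rho=t$ and $r=-t$. Then $\omega=\omega'$ and $T=E$ almost surely. With $z:=t/(1-t)\in(0,\frac12]$, the measures in~\eqref{eq:phi} become
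\[
\phi_z[\omega]\propto z^{|\omega|}|\cZ(\omega)|^2\propto(4z)^{|\omega|}4^{k(\omega)},\qquad \pi_z[\omega]\propto\phi_z[\omega]\,2^{-R(\omega)},
\]
where, by~\eqref{eq:rank}, $R(\omega)$ is the rank of the form $|\gamma\cap\gamma'|\bmod2$ on the cycle space $\cZ(\omega)$. Thus $\phi_z$ is the free FK measure with $q=4$ and $p/(1-p)=4z$. It is subcritical for $z<\frac12$, and exactly critical at zero temperature. To cover this endpoint, we strengthen~\eqref{eq:dom}.

\begin{lemma}\label{lem:strict}
There is $\varepsilon\in(0,\frac12)$ such that $\pi_z\st\phi_{(1-\varepsilon)z}$ for all $n\geq1$ and $z\in[\frac14,\frac12]$.
\end{lemma}

The proof is given in Appendix~\ref{sec:strict}.

\begin{proof}[Proof of Theorem~\ref{thm:potts}]
We have
\[
4\cdot\mathbf 1_{\{\chi_x=\chi_y\}}-1=\eta^\pm_x\eta^\pm_y\,(\sigma_x\sigma_y+\sigma'_x\sigma'_y)+\sigma_x\sigma_y\sigma'_x\sigma'_y.
\]
By Proposition~\ref{prop:rep}, each of the three spin products has expectation at most $\pi_z[x\leftrightarrow y]$ in modulus. Use~\eqref{eq:dom} if $z\leq\frac14$ and Lemma~\ref{lem:strict} otherwise. As $\phi_z$ is stochastically increasing in $z$, in both cases $\pi_z\st\phi_{(1-\varepsilon)/2}$. This measure is subcritical and does not depend on $\beta$, so~\ref{F:fk} completes the proof.
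\end{proof}

\begin{remark}
The radical of the form defining $R$ is the bicycle space of $\omega$, which for planar graphs is related to the straight-ahead walks of the medial graph~\cite{RR78}. This links $\pi_z$ to a Manhattan mirror model with loop weight $2$. For loop weight $1$, Li~\cite{Li21} combined confinement by mirrors with an enhancement argument. The mirror model with loop weight $2$ that corresponds to the self-dual AT model is studied by Ryan~\cite{Rya26}. Our proofs do not use these descriptions.
\end{remark}

\appendix
\section{Strict stochastic domination}\label{sec:strict}
The argument is of enhancement type, in the tradition of~\cite{AG91,BGK93}.

\begin{proof}[Proof of Lemma~\ref{lem:strict}]
Write $\phi=\phi_z$, $\pi=\pi_z$ and $\nu=\phi_{(1-\varepsilon)z}$. A \emph{domino} is the set of seven edges of two unit squares with a common side. For each $e\in E$, fix a domino $D_e\subseteq E$ containing $e$, and let $B_e$ be the set of edges of $E$ that touch a vertex of $D_e$. Then $|B_e|\leq17$, and each edge lies in at most $N$ of the sets $B_e$, for an absolute constant $N$.

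Fix $e\in E$ and $\xi\subseteq E\setminus B_e$, and let $\phi^\xi,\pi^\xi,\nu^\xi$ be the measures conditioned on $\omega\setminus B_e=\xi$. Opening one edge raises $\dim\cZ(\omega)$ by at most $1$ and $R(\omega)$ by at most $2$. Since $z\in[\frac14,\frac12]$, there is an absolute constant $\delta\in(0,1)$ such that $\phi^\xi$ and $\pi^\xi$ give mass at least $\delta$ to each configuration in $B_e$.

For an increasing function $g$, set $\nabla_{e'}g(\omega):=g(\omega\cup\{e'\})-g(\omega\setminus\{e'\})\geq0$. Let $M_{e'}(g)$ be the maximum of $\nabla_{e'}g(\omega)$ over all $\omega$ with $\omega\setminus B_e=\xi$. Then
\begin{equation}\label{eq:M}
\delta M_{e'}(g)\leq\pi^\xi[\nabla_{e'}g]\leq M_{e'}(g)\qquad\text{for }e'\in B_e.
\end{equation}

\noindent\textbf{Step 1.} Comparison of $\nu^\xi$ and $\phi^\xi$.

Pointwise, $\nu^\xi\geq(1-\varepsilon)^{17}\phi^\xi\geq(1-17\varepsilon)\phi^\xi$. On the support of these measures, we have $0\leq g-g(\xi)\leq\sum_{e'\in B_e}M_{e'}(g)$. Therefore
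\begin{equation}\label{eq:loss}
\nu^\xi[g]-\phi^\xi[g]\geq-17\varepsilon\sum_{e'\in B_e}M_{e'}(g).
\end{equation}

\noindent\textbf{Step 2.} Comparison of $\phi^\xi$ and $\pi^\xi$.

Let $w(\omega):=2^{R(\xi)-R(\omega)}$. On the support of $\phi^\xi$, this function is decreasing with values in $(0,1]$, and $\pi^\xi\propto w\,\phi^\xi$. By the FKG inequality,
\[
\phi^\xi[g]-\pi^\xi[g]=\frac{\mathbf{Cov}_{\phi^\xi}(g,-w)}{\phi^\xi[w]}\geq\mathbf{Cov}_{\phi^\xi}(g,-w).
\]
For increasing $u$, put $\Delta(u):=\phi^\xi[u\mid e\in\omega]-\phi^\xi[u\mid e\notin\omega]$. Applying the FKG inequality to $\omega\mapsto u(\omega\cup\{e\})$ gives
\[
\Delta(u)\geq\phi^\xi[\nabla_eu\mid e\notin\omega]\geq\delta M_e(u).
\]
Decompose the covariance according to the state of $e$. The conditional covariances are non-negative, so
\[
\mathbf{Cov}_{\phi^\xi}(g,-w)\geq\phi^\xi[e\in\omega]\,\phi^\xi[e\notin\omega]\,\Delta(g)\,\Delta(-w)\geq\delta^4M_e(g)\,M_e(-w).
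\]

No edge of $\xi$ touches $D_e$. For $\zeta\subseteq D_e$, the space $\cZ(\xi\cup\zeta)$ is thus the orthogonal direct sum of $\cZ(\xi)$ and $\cZ(\zeta)$, and $R(\xi\cup\zeta)=R(\xi)+R(\zeta)$. The two squares of $D_e$ have even length and one edge in common, so $R(D_e)=2$. The graph $D_e\setminus\{e\}$ has a single cycle, of even length, so $R(D_e\setminus\{e\})=0$. Hence $M_e(-w)\geq\frac34$, and
\begin{equation}\label{eq:gain}
\phi^\xi[g]-\pi^\xi[g]\geq\tfrac34\delta^4M_e(g).
\end{equation}

\noindent\textbf{Step 3.} Conclusion.

Let $\mathcal K$ be the Markov operator that picks $e\in E$ uniformly and resamples $B_e$ according to $\nu$, given the other edges. Add~\eqref{eq:loss} and~\eqref{eq:gain}, use~\eqref{eq:M}, average over $\xi$ under $\pi$, and sum over $e$. This gives
\[
|E|\,\big(\pi[\mathcal Kg]-\pi[g]\big)\geq\Big(\frac34\delta^4-\frac{17\varepsilon N}{\delta}\Big)\sum_{e\in E}\pi[\nabla_eg].
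\]
With $\varepsilon:=\delta^5/(34N)$, we get $\pi[g]\leq\pi[\mathcal Kg]$ for every increasing $g$. Since $\nu$ is strictly positive and satisfies the lattice condition, $\mathcal K$ maps increasing functions to increasing functions. So $\pi[g]\leq\pi[\mathcal K^jg]$ for all $j\geq1$. The chain is irreducible and aperiodic with stationary law $\nu$, and letting $j\to\infty$ yields $\pi[g]\leq\nu[g]$.
\end{proof}

\end{document}
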